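# Doubly Transitive Codes Approach Capacity With a Polynomial Gap on Erasure and Gaussian Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how quickly binary linear codes with a doubly transitive permutation group approach capacity. For BCH codes on the erasure channel, sharp threshold theorems give a gap of order $1/\log N$ at blocklength $N$. We show that a gap of $N^{-c}$ suffices, for a constant $c>0$. The result holds for every doubly transitive code, on the erasure channel, the binary-input Gaussian channel, and a wider class of symmetric channels. In particular, extended BCH codes have a finite scaling exponent on these channels under block-MAP decoding, and runlength-limited subsets of their cosets inherit this guarantee.

**Index Terms.** Doubly transitive codes, BCH codes, scaling exponent, BMS channels, runlength-limited constraints.

## I. Introduction

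Rameshwar and Kashyap [1] obtain runlength-limited (RLL) codes for noisy channels as subcodes of Reed-Muller (RM) codes, and they close by proposing general doubly transitive codes as parent codes. The reliability of such a scheme is inherited from its parent. This raises a basic question about binary memoryless symmetric (BMS) channels: how long must a doubly transitive code be in order to operate within $\delta$ of capacity?

For BCH codes on the binary erasure channel (BEC), the known bound is exponential in $1/\delta$. We prove a polynomial bound, both for the BEC and for the binary-input additive white Gaussian noise (BI-AWGN) channel.

### A. Prior Approaches

Kudekar et al. [2] proved that doubly transitive codes achieve the capacity of the BEC. Their proof applies the Friedgut-Kalai theorem [3] and gives a gap $O(1/\log N)$. For general monotone functions with cyclic symmetry, that threshold width cannot be improved.

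More is known for RM codes. They achieve capacity on all BMS channels [4]–[6], by proofs that use their nested structure. Their block error threshold is almost optimally sharp [7], and on the BEC their gap was recently shown to be $N^{-1/2+o(1)}$ [8]. We could not consult the full text of [8], so we cannot exclude some overlap of technique. For general doubly transitive codes of rate $R$ on noisy channels, the strongest result we know of in the literature requires a Bhattacharyya parameter below $1-R$ [9], which falls short of capacity.

### B. Our Contributions

We prove a polynomial gap assuming only linearity and double transitivity. Our exponent is not explicit, and the binary symmetric channel (BSC) is not covered.

The proof moves through channels of equal capacity in the "more capable" order [10]. Along this path, the conditional entropy of the codeword decreases at a speed that measures how often a bit is *partly* known. We show that this speed is large unless the entropy is already polynomially close to its ideal value. This step is modelled on the boundary inequalities of Talagrand and of Eldan and Gross [11] and on noise sensitivity [12]. Our functions are not monotone, and the symmetry of the posterior covariance matrix takes the place of monotonicity.

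Section II collects preliminaries and Section III states the results. Section IV supplies a qualitative starting bound. Section V constructs the path, Sections VI and VII prove estimates along it, and Section VIII combines them. Section IX concludes.

## II. Notation and Preliminaries

### A. Notation

We write codewords multiplicatively, so a linear code $\mathcal C$ is a subgroup of $\{\pm1\}^N$. Coordinates are $0,\dots,N-1$, products of vectors are coordinatewise, and $x_S=\prod_{j\in S}x_j$. Throughout, $\mathcal C$ has rate $R$ and is *doubly transitive*: its permutation group is transitive on ordered pairs of distinct coordinates.

The letters $c$ and $K$ denote small and large positive constants. They are independent of the code and may change between occurrences. We assume that $N$ is large. The norm $\|\cdot\|$ is the $L^2$ norm.

### B. Information Theoretic Preliminaries

A BMS channel $W$ is described by the law of $Y$, half its log-likelihood ratio, under input $+1$. Put $u=\tanh Y$. The channel is a mixture of BSCs with known reliability $|u|$. For the BI-AWGN channel of signal-to-noise ratio (SNR) $\sigma$, we have $Y\sim\mathcal N(\sigma,\sigma)$.

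Let $X$ be a uniform codeword. Its posterior is proportional to $\prod_j(1+u_jx_j)$. Let $m_j$ be the posterior mean of $X_j$. Let $t_S$ be the posterior mean of $X_S$ when the outputs in $S$ are discarded, and write $t_j=t_{\{j\}}$.

Unless stated otherwise, expectations assume that the all-ones word is sent, so the $Y_j$ are i.i.d. A function invariant under all maps $Y\mapsto xY$, $x\in\mathcal C$, has the same law under a uniform codeword. Hence, if $\phi$ does not depend on $(Y_j)_{j\in S}$ and $\phi(xY)=x_S\phi(Y)$ for all $x\in\mathcal C$, then
$$\mathbb E\phi=\mathbb E[t_S\phi].\tag{1}$$
In particular, $\mathbb Et_0^{2k-1}=\mathbb Et_0^{2k}$. With $\omega(t)=t^2(1-t^2)$, set
$$q=\mathbb Et_0^2,\qquad v=q(1-q)=\operatorname{Var}t_0,\qquad b=\mathbb E\,\omega(t_0)=\mathbb E[t_0^2(1-t_0)^2].$$

Write $\partial_j=\partial/\partial Y_j$. The matrix $(\partial_jm_i)$ is the posterior covariance matrix, so it is symmetric. Since $m_j=(t_j+u_j)/(1+u_jt_j)$, it follows that
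$$e^{-2|Y_0|}|\partial_jt_0|\le e^{2|Y_j|}|\partial_0t_j|\qquad(j\ne0).\tag{2}$$

A bit of mean $t$ has entropy $h(t)=1-\sum_{k\ge1}a_kt^{2k}$, where $a_k=1/(2k(2k-1)\ln2)$. Put $\mu_k=\mathbb Eu^{2k}$. The information that $W$ conveys about this bit is
$$I_W(t)=\sum_ka_k\mu_k(1-t^{2k})=C(W)(1-t^2)+\omega(t)\Lambda_W(t),$$
where $C(W)$ is the capacity and
$$\Lambda_W(t)=\sum_{n\ge0}t^{2n}\sum_{k\ge n+2}a_k\mu_k .$$

Define
$$F(W)=H(X\mid Y)/N,\qquad \Delta(W)=F(W)-(R-C(W))_+\ge0.$$
Changing the channel one coordinate at a time gives
$$F(W)-F(W')\le\sup_t\,[I_{W'}(t)-I_W(t)],\qquad \dot F=-\mathbb E\,\dot I(t_0),\tag{3}$$
where the dot denotes differentiation along a smooth family of channels. The chain rule gives $I(X;Y)\ge N\,\mathbb EI_W(t_0)$ and
$$F\le\mathbb Eh(m_0)\le h(\sqrt q),\qquad F\le R-C(W)(1-q).\tag{4}$$

### C. Analytic Preliminaries

Let $T_a$ be the Ornstein-Uhlenbeck semigroup on standard Gaussian space, so $\nabla T_a=e^{-a}T_a\nabla$. Let $\Phi$ be the standard normal distribution function. We use the Poincaré inequality and the following facts [13].

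* **(G1)** $\operatorname{Cov}(f,g)=\int_0^\infty\mathbb E\langle\nabla T_af,\nabla g\rangle\,da$.
* **(G2)** For an event $E$, both $\|T_a(1_Ef)\|^2$ and $\|1_ET_af\|^2$ are at most $\Pr(E)^{\tanh a}\|f\|^2$.
* **(G3)** If $0\le f\le1$, then $\Phi^{-1}\circ T_af$ is $(e^{2a}-1)^{-1/2}$-Lipschitz.
* **(G4)** $\mathbb E|f-T_af|\le K\sqrt a\,\mathbb E|\nabla f|$.
* **(G5)** The $r$-neighbourhood of a set $E$ has measure at least $\Phi(\Phi^{-1}(\Pr E)+r)$.

We also need a discrete fact.

* **(H)** Let $\epsilon$ be small. Suppose two finite-valued variables have maximal correlation at most $\sqrt{1-\epsilon}$ and marginal atoms of mass at least $e^{-K\ln^2(1/\epsilon)}$. For any number of i.i.d. copies of the pair, conditional expectation is a contraction $L^{2-\epsilon^2}\to L^2$ and $L^2\to L^{2+\epsilon^2}$. This also holds for Hilbert-valued functions.

To obtain (H), factor the operator, in either order, into an $L^2$ contraction and the noise operator of correlation $\sqrt{1-\epsilon}$. Then apply the general hypercontractivity theorem [14, Ch. 10].

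## III. Main Results

**Definition III.1.** A channel is *log-concave* if $Y$ has density $e^y\varphi(y)$, where $\varphi$ is even and compactly supported, and $e^{\alpha y^2/2}\varphi(y)$ is log-concave for some $\alpha>0$. Write $W\succ W'$ if the two channels have equal capacity and $\Lambda_W>\Lambda_{W'}$ on $[0,1]$. A channel $W$ is *admissible* if $W\succ W_1$ for some log-concave $W_1$.

**Proposition III.1.** *Every BEC and every BI-AWGN channel with capacity in $(0,1)$ is admissible.*

The proof is in Appendix A. Let $P_b$ and $P_B$ denote the bit-MAP and block-MAP error probabilities.

**Theorem III.1.** *Let $W$ be admissible, with capacity $C$. There are $c>0$ and $N_0$ such that every doubly transitive binary linear code of length $N\ge N_0$ and rate $R\in[C-c,C+c]$ satisfies*
$$\frac1NH(X\mid Y)\le(R-C)_++N^{-c}.$$
*If in addition $R\le C-N^{-c}$, then $P_b\le N^{-c}$.*

For BCH codes, the minimum distance turns this into a bound on block errors. Let $\kappa_d$ be the noiseless capacity of the $(d,\infty)$-RLL constraint.

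**Theorem III.2.** *Let $W$ be admissible, with capacity $C$. There is $c>0$ such that, for all large $N=2^m$, some extended primitive narrow-sense BCH code of length $N$ has rate at least $C-N^{-c}$ and $P_B\le N^{-c}$. For each $d$, the $(d,\infty)$-RLL words in some coset of this code form a code of rate at least $\kappa_d+C-1-N^{-c}$ with the same error bound.*

Both theorems are proved in Section VIII.

## IV. A Qualitative Bound for Log-Concave Channels

**Proposition IV.1.** *If $W_1$ is log-concave, $N\to\infty$ and $\limsup R\le C(W_1)$, then $F(W_1)\to0$.*

We decompose a posterior mean into asymptotically Gaussian polynomials. This is a limiting form of the decompositions in [15] and [16], and is related to the fourth moment theorem [17].

*Proof.* Dilating $\varphi$ slightly raises the capacity and changes $I_{W_1}$ little. By (3), we may therefore assume $\limsup R<C(W_1)$.

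Suppose $|Y|\le B$. Degrade $W_1$ by outputting $D$ independent signs of mean $Y/B$. For a large fixed $D$, the degraded channel has capacity above $\limsup R$. By (4), its value of $q$ is bounded away from zero.

Let $\phi(Y)$ be the conditional expectation, given $Y$, of $t_0$ for the degraded channel. Then $\mathbb E\phi\ge c$, and $\phi$ is *covariant*: $\phi(xY)=x_0\phi(Y)$ for $x\in\mathcal C$. It is a polynomial of degree at most $D$ in each $Y_j$.

Expand $\phi$ in products of the orthonormal polynomials $1,e_1,\dots,e_D$ of $Y$. The *level* of a product is its number of nonconstant factors. The level-$k$ part of $\phi$ has norm at most $\rho^k$, where $\rho<1$ is the maximal correlation of the degradation.

*Step 1: Gaussian coordinates.* Take all limits along an arbitrary nonprincipal ultrafilter. A level-$k$ polynomial has a symmetric coefficient tensor $J$. Call a bounded sequence of them *diffuse* if $\max_j\|J(j,\cdot)\|\to0$. By double transitivity, every positive level of $\phi$ is diffuse.

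Multiply a diffuse polynomial with tensor $J$ by a polynomial of bounded norm with tensor $J'$. At each shared coordinate, write $e_re_{r'}$ as $\delta_{rr'}$ plus a function of mean zero. A shared coordinate is thus either contracted or survives. By orthogonality and Cauchy-Schwarz, the terms with a surviving shared coordinate have squared norm at most
$$K\sum_j\|J(j,\cdot)\|^2\|J'(j,\cdot)\|^2=o(1).\tag{5}$$
For polynomials of bounded degree, such errors also vanish in every $L^r$, $r<\infty$, and in Sobolev norm. Denote by $P\diamond Q$ the part of $PQ$ with no shared coordinate.

Diffuse level-$k$ sequences, modulo null sequences, form a Hilbert space. Call an element *primitive* if it is orthogonal to all $\diamond$-products of diffuse elements of lower positive levels.

Every proper matrix flattening of a primitive tensor has operator norm $o(1)$. Otherwise its top singular vectors, being bounded multiples of contractions of $J$, would be diffuse, and their product would correlate with $J$.

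For a primitive $z$, define $D_z$ by replacing each $e_r(Y_j)$ in $z$ with the operator $\lambda_{j,r}\psi=\mathbb E_{Y_j}[e_r(Y_j)\psi]$. Partial contractions of $z$ are negligible. Hence, in the limit,
$$zP=z\diamond P+D_zP,\qquad D_z(z_1\diamond\cdots\diamond z_n)=\sum_i\langle z,z_i\rangle\mathop{\diamond}_{l\ne i}z_l$$
for primitive $z_i$.

By induction on the level, the levels of $\phi$ lie in the closed span of the $\diamond$-monomials in countably many orthonormal primitives $z_i$, of levels $d_i$. The displayed identities are the Hermite recursion. So $z=(z_i)$ converges in moments to an i.i.d. standard Gaussian sequence, and $\phi$ becomes a function $G(z)$ with $\mathbb EG>0$. The operator $D_{z_i}$ becomes differentiation in $z_i$.

The same expansion gives $\sum_{j,r}(\lambda_{j,r}z_i)(\lambda_{j,r}z_l)\to d_i\delta_{il}$. Thus, for finitely supported $w$, in the limit,
$$|\nabla_Y(w\cdot z)|^2\le K|w|_*^2,\qquad |w|_*^2:=\sum_id_iw_i^2.\tag{6}$$

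The Hermite components of $G$ decay exponentially. By Mehler's formula, $G$ and its derivatives are analytic in any finite set of variables, for almost every value of the others. The zero-one law then gives $G\ne0$ almost surely.

*Step 2: Differentiation preserves covariance.* Put $e_\pm(y)=(1\pm y/\mathbb EY)/2$ and $\check\psi(y)=\psi(-y)$. In $D_z$, replace each $\lambda_r$ by
$$O_r\psi=\lambda_r(\psi)e_++\lambda_r(\check\psi)e_- .$$
The resulting operator commutes with all sign changes. The difference $O_r-\lambda_r$ kills constants and takes values of mean zero, so by (5) the replacement has no effect in the limit. The norms of these operators on level $k$ grow polynomially in $k$, so they preserve exponential decay. Therefore every partial derivative $G'$ of $G$, of any order, is represented by covariant functions.

*Step 3: A posterior sample.* Draw $X'$ from the posterior given $Y$. Given $X'=x$, the density of $Y$ is proportional to
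$$\frac{e^{\langle y,\mathbf 1+x\rangle}\prod_j\varphi(y_j)}{\sum_{x''\in\mathcal C}e^{\langle y,x''\rangle}}.$$
This density is $\alpha$-strongly log-concave and invariant under $y\mapsto xy$. In particular, $X'Y$ has the law of $Y$.

Put $z'=z(X'Y)$ and $\Gamma(w)=|\nabla_Y(w\cdot(z-z'))|^2$. The function $w\cdot(z-z')$ is odd under $y\mapsto xy$. The Brascamp-Lieb variance inequality [18] therefore gives
$$\alpha\,\mathbb E(w\cdot(z-z'))^2\le\mathbb E\,\Gamma(w).\tag{7}$$
Pass to the joint limit of $(z,z',X_0',\Gamma)$. By (6), the quadratic form $\Gamma$ is bounded in the norm $|\cdot|_*$.

Step 2 gives $G'(z')=X_0'G'(z)$ for every derivative $G'$. Now differentiate the covariance identity for a representative of $G'$ with respect to $Y$. Using the chain rule and $\nabla G'(z')=X_0'\nabla G'(z)$, we get
$$\Gamma(\nabla G'(z))=0\quad\text{almost surely}.$$
To justify the chain rule, first replace $G'$ by a polynomial $P$. By (5) and (6), the resulting mean square error is at most $K\,\mathbb E|\nabla(P-G')|_*^2$, which can be made arbitrarily small.

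Let $\mathcal K$ be the $|\cdot|_*$-closed span of all the vectors $\nabla G'(z)$. By analyticity, changing finitely many $z_i$ does not change $\mathcal K$. So $\mathcal K$ is deterministic, by the zero-one law. Since $\Gamma$ vanishes on $\mathcal K$, (7) gives $w\cdot z=w\cdot z'$ for every $w\in\mathcal K$.

As $\nabla G\in\mathcal K$, the function $G$ depends only on these linear forms. Hence $G(z)=G(z')=X_0'G(z)$, and so $X_0'=1$ almost surely. Finally, $\Pr(X_0'=-1)=\mathbb E(1-m_0^2)/2$, and (4) gives $F\to0$. ∎

## V. An Interpolating Family of Channels

### A. Construction

Fix $W\succ W_1$ with capacity $C$. Choose a channel $V\succ W_1$ with bounded $Y$ (see Appendix A). Consider the following channel. Its first output is an erasure with probability $\varepsilon_0$. Otherwise it comes from $V$ with probability $p$ and from $W_1$ with probability $1-p$, and the choice is known. Its second output is an independent BI-AWGN observation of SNR $\sigma$.

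The capacity and $\Lambda(t)$ are continuously differentiable in $(p,\sigma,\varepsilon_0)$, up to $\sigma=0$ and uniformly in $t$. This is because they are expectations of power series in $\tanh Y$ with bounded coefficients. The capacity has positive derivative in $\sigma$, and is independent of $p$ at $\sigma=0$.

Choose $p_0$, then $\varepsilon_0$, then $\tau_0$ sufficiently small. For $p\in[p_0,2p_0]$ and $|R-C|,|\tau|\le\tau_0$, choose $\sigma$ so that the capacity is $R+\tau$. Then $\sigma$ stays in a compact subset of $(0,\infty)$, and $d\sigma/d\tau\asymp1$. In the coordinates $(p,\tau)$,
$$\Lambda_{W_1}\le\Lambda\le(1-\tau_0)\Lambda_W,\qquad\partial_p\Lambda\ge c.\tag{8}$$

Put $v^*=q$ for $\tau<0$ and $v^*=1-q$ for $\tau>0$. On each side, $v^*$ decreases with $|\tau|$. By the I-MMSE identity [19], $\partial_\tau I(t)=e(t)/e(0)$, where
$$e(t)=(1-t^2)\,\mathbb E\frac{1-u^2}{1-u^2t^2}.$$
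Here $e(t)\asymp1-t^2$ and $e(0)-e(t)\asymp t^2$. Thus (3) gives
$$-\partial_p\Delta\ge cb,\qquad-\operatorname{sgn}(\tau)\,\partial_\tau\Delta\asymp v^*.\tag{9}$$

Under a uniform codeword, $t_0$ is a martingale in $\sigma$. For even $\psi\in C^2$, Itô's formula gives
$$\frac d{d\sigma}\mathbb E\psi(t_0)=\frac12\sum_{j\ne0}\mathbb E[\psi''(t_0)(\partial_jt_0)^2],\qquad\chi:=\frac{dq}{d\sigma}=\sum_{j\ne0}\mathbb E(\partial_jt_0)^2.\tag{10}$$

Write $Y_j=\ell(\xi_j)$, with $\ell$ increasing and the $\xi_j$ standard Gaussian. Since $Y_j$ is a bounded variable plus a Gaussian, $\ell(\xi)=\sqrt\sigma\,\xi+O(1)$. Comparing hazard rates in each tail gives $\ell'\asymp1$, and differentiating gives $|\ell''|\le K(1+|\xi|)$. From now on, $T_a$ and $\nabla_j$ act on $\xi$. Set
$$g_j=\frac{\ell'(\xi_j)(1-m_j)}{2\sup\ell'}\in[0,1],\qquad\text{so that}\quad\nabla_ig_j=\nabla_jg_i.\tag{11}$$

### B. Approximate Independence

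**Lemma V.1.** *For each $p$, the following hold for all $\sigma$ outside a set of measure $N^{-1/20}$. We call these values of $\sigma$ typical.*

*(i) Let $f_j=\psi(T_{a'}\Theta_j)$. Here $a'\ge0$, $\Theta_j$ is $g_j$ or $\omega(t_j)$, and $\psi$ is $M$-Lipschitz with $M\ge1$ and $|\psi|\le2$. Let $f'_j$ be another such family. Then, for $a\ge0$ and $j\ne0$,*
$$\mathbb E|T_a(f_0f_j')-T_af_0\,T_af_j'|\le MN^{-1/50}.$$

*(ii) For every set $S$, $\ \mathbb E\prod_{j\in S}t_j^2\le q^{|S|}+|S|^2N^{-1/50}$.*

The proof is in Appendix B.

## VI. Bounds Away From the Threshold

### A. Nearly Decoded Bits

**Proposition VI.1.** *Put $L=\ln(1/(1-q))$. At a typical $\sigma$ with $K\le L\le c\ln N$,*
$$dL/d\sigma\ge c\min(L^{3/2},\ln N).$$

*Proof.* Put $s=1-q$ and $a=\max(L^{-1/2},K_0L/\ln N)\le1$, where $K_0$ is a large constant. Define
$$P_j=T_ag_j+s,\qquad Q_j=T_aP_j,\qquad H_{ij}=\nabla_jP_i=H_{ji}\quad(i\ne j).$$
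By (G3),
$$\sum_jH_{ij}^2\le\Omega P_i^2,\qquad\Omega=KL/a\le KL^{3/2}.\tag{12}$$
Since $1-m_0=(1-u_0)(1-t_0)/(1+u_0t_0)$, we have $\mathbb E[g_0\mid\xi_0]\le e^{2|Y_0|}s$. The Poincaré inequality in the other variables gives
$$\|Q_0\|^2\le Ks^2+\sum_{j\ne0}\|T_aH_{0j}\|^2.\tag{13}$$

Take a partition of unity $(\psi_y)$ on $[s,2]$, indexed by $O(L)$ dyadic values $y$. We require $\psi_y$ to be supported on $[y/2,2y]$ and $K/s$-Lipschitz. Fix $y$, and put
$$\pi_j=T_a\psi_y(P_j),\qquad H'_{ij}=T_a(H_{ij}\psi_y(P_j)),\qquad\pi_*=L^{-6}.$$
We bound $\sum_j\mathbb E(H'_{0j})^2$ on three events.

First, consider the event $T_a(P_0\psi_y(P_j))>Q_0\pi_j+s\pi_*$. By Lemma V.1, it has probability at most $N^{-1/100}$. By (G2), its total contribution is at most $K\Omega N^{-ca}\le s^2$.

Second, suppose this event fails and $\pi_j\le\pi_*$. Cauchy-Schwarz gives
$$(H'_{0j})^2\le T_a(H_{0j}^2/P_0)\cdot2\pi_*Q_0.$$
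By (12), the total contribution is at most $2\pi_*\Omega\|Q_0\|^2$.

Third, suppose $\pi_j>\pi_*$. Here we sum along columns. By symmetry and (12), $\sum_i(H'_{ij})^2\le4\Omega y^2$. By transitivity, the contribution is at most $4\Omega y^2\Pr(E)$, where $E=\{\pi_0>\pi_*\}$. If $y\le s^{0.8}$, this is at most $4\Omega s^{1.6}$.

If $y>s^{0.8}$, Markov's inequality gives $\Pr(E)\le s^{0.1}$. By (G5), the $\sqrt a$-neighbourhood of $E$ has measure at least $e^{c\sqrt{aL}}\Pr(E)$. On that neighbourhood, (G3) gives $\pi_0\ge\pi_*^2$, and hence $Q_0\ge y\pi_*^2/2$. Therefore
$$y^2\Pr(E)\le4\pi_*^{-4}e^{-cL^{1/4}}\|Q_0\|^2.$$

Summing over $y$ costs a factor $O(L^2)$. For large $L$, (13) becomes $\|Q_0\|^2\le\frac12\|Q_0\|^2+\frac12s^{3/2}$.

Since $g_0\ge c(1-u_0)(1-t_0)$, it follows that $\|T_{2a}(1-t_0)\|^2\le Ks^{3/2}$. On the other hand, $\|1-t_0\|^2=s$ and $\|\nabla t_0\|^2\le K\chi$. Jensen's inequality in the Hermite expansion gives $\|T_{2a}(1-t_0)\|^2\ge se^{-Ka\chi/s}$. Thus $dL/d\sigma=\chi/s\ge cL/a$. ∎

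### B. Nearly Unknown Bits

**Proposition VI.2.** *Suppose $\epsilon\le c$ and $\epsilon^7\ln N\ge1$. If $q(\sigma_0)\le\epsilon^2$, then $q(\sigma_0-K\epsilon)\le N^{-\epsilon^7}$.*

*Proof.* Choose a typical $\sigma\in[\sigma_0-\epsilon,\sigma_0]$ with $\chi\le2/\epsilon$. Put $n=\lfloor\epsilon^5\ln N\rfloor$. All sets $S$ below have size at most $n+1$.

*Step 1: Short parities are nearly unknown.* For $k\notin S$, let $\langle\cdot\rangle$ denote the posterior without the outputs in $S\cup\{k\}$. Let $\bar t_k$ be the average of $t_k$ over $(u_i)_{i\in S}$. Then
$$\Big\langle\prod_{i\in S}(1+u_iX_i)\Big\rangle(t_k-\bar t_k)=\sum_{A\subseteq S}u_A\,\langle X_A(X_k-\bar t_k)\rangle.$$
The first factor is at most $2^{|S|}$. Extracting a coefficient costs a factor $K^{|S|}$ in $L^2$. By the Poincaré inequality and double transitivity, $\|t_k-\bar t_k\|^2\le K|S|\chi/N$. Hence
$$\mathbb E\langle X_A(X_k-\bar t_k)\rangle^2\le\varrho:=N^{-1+K\epsilon^5}.\tag{14}$$

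Apply (14) with $S\setminus\{k\}$ in place of $S$, for each $k\in S$ in turn. This gives $\|t_S-\prod_{k\in S}t_k\|\le2|S|\sqrt\varrho$. By Lemma V.1,
$$\mathbb Et_S^2\le2\epsilon^{2|S|}+N^{-1/60}.$$

Let $q_S(\theta)$ be the mean of $t_S^2$ when the reliabilities are fixed to $\theta\in[0,1)^N$. It increases in each $\theta_k$. For $k\notin S$, observing output $k$ changes $t_S$ by $u_k\operatorname{Cov}(X_S,X_k)/(1+u_k\langle X_k\rangle)$. So (14) also shows that erasing this output changes $q_S(|u|)$ by at most $K\varrho$ in $L^1$.

*Step 2: The bound holds for almost all reliabilities.* Cap $|Y_j|$ at $\ln(1/\epsilon)$ and round it down to a multiple of $\epsilon$. Then take $\tanh$, and replace the result by $0$ with probability $\epsilon$. Call the outcome $\theta_j$.

Monotonicity gives $q_S(\theta)\le\mathbb E[q_S(|u|)\mid\theta]$. By the Efron-Stein inequality and (H), the right side has variance at most $N(K\varrho)^{1+\epsilon^2/2}\le N^{-\epsilon^2/3}$. Chebyshev's inequality yields
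$$\Pr\big(q_S(\theta)>3\epsilon^{2|S|}\big)\le N^{-\epsilon^2/4}.\tag{15}$$

*Step 3: A spectral inequality.* Consider the channel with reliabilities $\theta$ and output signs $Z$. Generate $Z_j$ from $\theta_j$ and an independent uniform variable $U_j$. Let $W''$ be this channel followed by erasures and then sign flips, each of probability $\epsilon$.

Average $t_0$ for $W''$ over the flips to obtain $\phi'$, and then over the erasures to obtain $\phi(\theta,Z)$. The function $\phi$ is covariant, and $\mathbb E\phi=q(W'')$.

For fixed $\theta$, let $y_A$ be the squared norm of the component of $\phi$ on the set $A$ in the orthogonal decomposition in $U$. Define $y'_A$ likewise for $\phi'$. A flip has correlation at most $1-2\epsilon$, and averaging over erasures acts only on $\theta$. Hence
$$\sum_A(1-2\epsilon)^{-2|A|}\,\mathbb Ey_A'\le1,\qquad\mathbb Ey_A\le\mathbb Ey'_A.\tag{16}$$

Let $\phi_A$ be the coefficient of $Z_A$ when $\phi$ is viewed as a polynomial in $(Z_j)_{j\in A}$. Up to the common factor $\prod_{j\in A}(1-\theta_j^2)$, we have $y_A=(\mathbb E_Z\phi_A)^2$ and $\sum_{A'\supseteq A}y_{A'}=\mathbb E_Z\phi_A^2$. Identity (1) applies to $\phi_A$ with $S=A\cup\{0\}$. Therefore
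$$y_A\le q_{A\cup\{0\}}(\theta)\sum_{A'\supseteq A}y_{A'}.\tag{17}$$

Put $\mathcal S=\sum_A(1+\epsilon)^{|A|}\mathbb Ey_A$. We split this sum into three parts.

* Sets with $|A|>n$ contribute at most $e^{-\epsilon n}$, by (16).
* Off the exceptional events in (15), the remaining sets contribute at most $3\epsilon^2\sum_{A'}(1+2\epsilon^2)^{|A'|}\mathbb Ey_{A'}\le\mathcal S/2$, by (17).
* On its exceptional event, the sum in (17) has expectation at most $N^{-\epsilon^4/12}\sum_{A'\supseteq A}\mathbb Ey'_{A'}$, by Hölder's inequality and (H). Since $\binom r{\le n}\le\epsilon^{-n}(1+\epsilon)^r$, these terms total at most $N^{-\epsilon^4/12}(2/\epsilon)^n$.

Thus $q(W'')^2\le\mathcal S\le KN^{-\epsilon^6}$, and so $q(W'')\le N^{-\epsilon^7}$.

*Step 4: Return to the family.* Observing output $k$ increases $q$ by $\mathbb E[\operatorname{Cov}(X_0,X_k)^2\,\Xi(\langle X_k\rangle)]$, where the posterior omits outputs $0$ and $k$, and $\Xi(t)=\sum_{i\ge1}\mu_it^{2i-2}$. So $q$ is monotone in the function $\Xi$.

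Passing from our channel to $W''$ lowers every $\mu_i$, and lowers $\sum_i\mu_i=\mathbb E\sinh^2Y$ by at most $K\epsilon$. Lowering $\sigma$ by $r$ lowers every $\mu_i$, and lowers $\mu_1$ by at least $cr$. Hence $q(\sigma-K\epsilon)\le q(W'')$. ∎

## VII. A Lower Bound on the Partly Known Bits

The next proposition bounds the speed $b$ in (9) from below. For small $\eta$, put
$$\mathcal B=\{t:\eta<|t|<1-\eta\},\qquad\chi_\eta=\sum_j\mathbb E[1\{t_0\notin\mathcal B\}(\partial_jt_0)^2].$$

**Proposition VII.1.** *Let $r>0$, $\beta\ge N^{-1/200}$ and $\eta=\beta^{1/4}$. Suppose that, at a typical $\sigma$ with $v>0$,*
$$b\le\beta v,\qquad\chi\le K_1v/r,\qquad\chi_\eta\le K_1\eta v/r.$$
*Then, for a constant $c$ that also depends on $K_1$,*
$$\beta\ge c\min\big\{1,\ r\ln N,\ (r\ln(1/v))^{16/17}\big\}.$$

*Proof.* Suppose not, and put $\nu=\beta/r$. Then $\beta$ and $\nu/\ln N$ are as small as we wish, and $\nu\le\beta^{-1/16}\ln(1/v)$.

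Let $f=\min(1,(3t_0-1)_+)$. Since $|f-t_0|\le K|t_0|(1-t_0)$, we have $\|f-t_0\|^2\le Kb$. Hence $v/4\le\operatorname{Var}f\le3v$. Similarly,
$$g_0=w(\xi_0)(1-f)+\zeta,\qquad\|\zeta\|^2\le Kb,$$
where $w=\ell'(\xi_0)(1-u_0)/(2\sup\ell')$. We follow $\operatorname{Var}T_af$ as $a$ grows.

*Short and long times.* The gradient of $f$ is supported on an event of probability at most $Kb$. So $\mathbb E|\nabla f|\le K\sqrt{b\chi}\le Kv\sqrt\nu$. By (G4),
$$\operatorname{Var}T_{a_1}f\ge v/5\quad\text{for }a_1=c_1/\nu,$$
where $c_1$ is a small constant. One of $f$ and $1-f$ is supported on an event of probability at most $Kv$. By (G2) and the spectral gap,
$$\operatorname{Var}T_{a_2}f\le v/10\quad\text{for }a_2=K_2/\ln(1/v),$$
where $K_2$ is a large constant. In particular, $a_1<a_2$.

*Intermediate times.* Fix $a\le a_2$. For $i\ne j$, put $H_{ij}=\nabla_jT_ag_i=H_{ji}$. Then $\sum_jH_{ij}^2\le K/a$ pointwise, and $\sum_j\|H_{0j}\|^2\le Kv/a$. Moreover,
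$$H_{0j}=-T_aw\cdot\nabla_jT_af+\nabla_jT_a\zeta,\qquad\|\nabla T_a\zeta\|^2\le Kb/a.$$
On $|\xi_0|\le1$, both $T_aw$ and $T_ae^{-2|Y_0|}$ are at least $c$. Consequently,
$$\|\nabla T_af\|^2\le K\sum_{j\ne0}\mathbb E[H_{0j}^2;\,|\xi_0|\le1]+Kb/a.$$

Put $\pi_j=T_a\omega(t_j)$, and call $j$ *heavy* if $\pi_j>\beta^{7/8}$. This has probability at most $\beta^{1/8}v$. Summing along rows or columns shows that pairs with a heavy member contribute at most $K\beta^{1/8}v/a$.

Next, the event $T_a(\omega(t_0)\omega(t_j))>\pi_0\pi_j+\beta^2$ has probability at most $N^{-1/100}$, by Lemma V.1. Applying (G2) with time $a/2$ bounds its contribution by $KN^{-ca}v/a$.

On the remaining event, apart from the term in $\zeta$, we have
$$|H_{0j}|\le K\,T_a\big(e^{-2|Y_0|}|\partial_jt_0|\,1\{\tfrac13\le t_0\le\tfrac23\}\big).$$
Split according to whether $t_j\in\mathcal B$, and note that $1_{\mathcal B}\le K\eta^{-2}\omega$. By Cauchy-Schwarz, the square of the right side is at most
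$$K\beta^{7/8}\,T_a\big(e^{-4|Y_0|}(\partial_jt_0)^21\{t_j\notin\mathcal B\}\big)+K\eta^{-2}\beta^{7/4}\,T_a\big((\partial_jt_0)^2\big).$$
Now use (2), the independence of $Y_j$ from $(t_j,\partial_0t_j)$, and double transitivity. The expectations sum to at most
$$K\beta^{7/8}\chi_\eta+K\beta^{5/4}\chi\le K\beta^{1/8}\nu v.$$

We have shown that
$$-\frac d{da}\operatorname{Var}T_af=2\|\nabla T_af\|^2\le Kv\Big(\frac{\beta^{1/8}+N^{-ca}}a+\beta^{1/8}\nu\Big).$$
Since $\nu a_2\le K_2\beta^{-1/16}$, the integral over $[a_1,a_2]$ is at most
$$Kv\Big(\beta^{1/16}+\int_{c\ln N/\nu}^\infty\frac{e^{-y}}y\,dy\Big)<\frac v{10}.$$
This contradicts the bounds at $a_1$ and $a_2$. ∎

## VIII. Proofs of the Main Theorems

Put $\mathcal A(p)=\int_{-\tau_0}^{\tau_0}\Delta(p,\tau)\,d\tau$, which is nonincreasing in $p$. We show that a short step in $p$ squares an upper bound on it.

**Lemma VIII.1.** *There are constants $L_0,\gamma,K$ with the following property. Let $L_0\le L\le\gamma\ln N$, and put*
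$$\delta=\max\{L^{-1/4},(L/\ln N)^{1/8}\},\qquad p'=p+K\delta^{1/17}.$$
*If $p_0\le p<p'\le2p_0$ and $\mathcal A(p)\le e^{-L}$, then $\mathcal A(p')\le e^{-2L}$.*

*Proof.* The following estimates hold at every parameter in $[p,p']$. By (9) and monotonicity,
$$v^*(\tau)\tau^2\le Ke^{-L}.\tag{18}$$
So $v^*\le e^{-L/2}$ at $\tau=\pm\delta/8$. Integrate Proposition VI.1 on the positive side. On the negative side, apply Proposition VI.2 with $\epsilon=c\delta$. For large $L_0$ and small $\gamma$, these results and (4) give
$$v^*\le e^{-10L},\qquad\Delta\le e^{-9L}\qquad\text{for }\delta/4\le|\tau|\le\tau_0.\tag{19}$$

Put
$$w(\tau)=e^{L|\tau|/\delta},\qquad\mathcal G=\int_{-\delta}^\delta\Delta w,\qquad\rho=c_2L\delta^{-1/17},$$
where $c_2$ is a small constant. We claim that
$$\int_{-\delta}^\delta bw\ge\rho\,\mathcal G\qquad\text{whenever }\mathcal G\ge e^{-3L}.\tag{20}$$
Initially $\mathcal G\le1$. Given (20), inequality (9) brings $\mathcal G$ below $e^{-3L}$ within a step $KL/\rho$. Together with (19), this proves the lemma.

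Suppose (20) fails. Put $r(\tau)=\min(|\tau|,\delta/L)$. Integration by parts, using (9) and (19), gives
$$\mathcal V:=\int_{-\delta}^\delta v^*rw\ge c\,\mathcal G.$$

We next replace $v^*$ by $v$. We have $v^*/2\le v\le v^*$ except where $v^*>1/2$. That set is an interval on one side of $0$, of length $\tau_1\le Ke^{-L/2}$, and it contributes $O(\tau_1^2)$ to $\mathcal V$. This is negligible if $\tau_1\le e^{-2L}$.

Otherwise, $\Delta\ge c\tau_1$ at $\tau=0$. By (9) and (19), $\int v^*\ge c\tau_1$ on the other side of $0$. Since $v^*\le1$ and $rw\ge|\tau|$, that side contributes at least $c\tau_1^2$. The regions $|\tau|\le e^{-2L}$ and $|\tau|\ge\delta/2$ are negligible. In either case,
$$\int_{e^{-2L}\le|\tau|\le\delta/2}vrw\ge c\,\mathcal V.$$

Divide this domain into intervals $I$ whose lengths are comparable to a small multiple of $r$. Their concentric triples $I^*$ can be taken to avoid $0$, lie in $[-\delta,\delta]$, and have bounded overlap. Both $r$ and $w$ vary by bounded factors on each triple. Some interval therefore satisfies
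$$\int_Ivrw\ge c\Big(\int_{I^*}v^*rw+\rho^{-1}\int_{I^*}bw\Big)>0.$$
Fix a value of $r$ on $I$, and let $\bar v$ be the average of $v$ on $I$. The averages of $v^*$ and $b$ on $I^*$ are at most $K\bar v$ and $K\rho r\bar v$. By monotonicity, $v^*\le K\bar v$ throughout $I$. Hence $\int_I\chi\le K\bar v$, and $v\ge\bar v/2$ on a constant fraction of $I$.

Put $\beta=K_3\rho r$, with $K_3$ large, and $\eta=\beta^{1/4}$. Choose an even $\psi$ with $\psi(0)=0$ and $0\le\psi''\le1$. Let $\psi''$ equal $1$ outside $\mathcal B$ and vanish for $2\eta\le|t|\le1-2\eta$. Then
$$\psi(1)\le K\eta,\qquad|\psi(t)-\psi(1)t^2|\le K\omega(t).$$
Integrate (10) between points in the two outer thirds of $I^*$ at which $b\le K\rho r\bar v$ and $v^*\le K\bar v$. This gives $\int_I\chi_\eta\le K\eta\bar v$.

By Markov's inequality, some point of $I$ satisfies the hypotheses of Proposition VII.1. It can be chosen typical, because $|I|\ge cN^{-2\gamma}$. Since $r\le\delta/L$, the proposition yields
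$$\rho\ge c\min\big\{L/\delta,\ \ln N,\ r^{-1/17}(\ln(1/v))^{16/17}\big\}.$$
By (18), either $\ln(1/v)\ge L/3$ or $r\le e^{-L/4}$. In both cases the right side is at least $cL\delta^{-1/17}$, with $c$ independent of $c_2$. For small $c_2$, this is a contradiction. ∎

*Proof of Theorem III.1.* By (3), (8) and (9), we have $\Delta(p_0,\tau)\le F(W_1)+|R-C|$. Proposition IV.1 therefore gives $\mathcal A(p_0)\le e^{-L_0}$ when $|R-C|$ is small and $N$ is large.

Apply Lemma VIII.1 with $L=L_0,2L_0,4L_0,\dots$, as long as $L\le\gamma\ln N$. The steps have total length at most
$$K\big(L_0^{-1/68}+\gamma^{1/136}\big).$$
This is less than $p_0$ if $L_0$ was chosen large and $\gamma$ small. Hence $\mathcal A(2p_0)\le N^{-\gamma}$. Since $\Delta$ is Lipschitz in $\tau$, we get $\Delta(2p_0,\tau)\le KN^{-\gamma/2}$.

Let $W^\varepsilon$ be $W$ followed by erasure with probability $\varepsilon$. Then $\Lambda_{W^\varepsilon}=(1-\varepsilon)\Lambda_W$. By (8) and (3), $\Delta(W^\varepsilon)\le KN^{-\gamma/2}$ for all small $\varepsilon\ge0$. Taking $\varepsilon=0$ proves the first assertion.

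Now take $c\le\gamma/5$ and $\varepsilon=N^{-c}$, and suppose $R\le C-\varepsilon$. By (3) and the bound $I_W(t)\ge C(1-t^2)$,
$$\varepsilon C(1-q(W))\le F(W^\varepsilon)\le KN^{-\gamma/2}.$$
Therefore $P_b\le(1-q(W))/2\le N^{-c}$. ∎

*Proof of Theorem III.2.* Extended primitive narrow-sense BCH codes are doubly transitive. Their successive dimensions differ by at most $m$, and the BCH bound gives $d_{\min}\ge2N(1-R)/m$ [20]. Choose one with rate in $[C-2N^{-c},C-N^{-c}]$.

Bit-MAP decoding followed by nearest-codeword decoding fails only if at least $d_{\min}/2$ bits are wrong. Thus $P_B\le2NP_b/d_{\min}\le KmN^{-c}$.

For the last assertion we average over cosets, as in [21]. There are at least $2^{N\kappa_d}$ constrained words and exactly $2^{N(1-R)}$ cosets. By symmetry, the decoder for a coset has the same error probability at each of its words. Decreasing $c$ completes the proof. ∎

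## IX. Conclusion

Double transitivity and linearity suffice for a polynomial gap to capacity on the erasure and Gaussian channels. We have not shown that the optimal gap $N^{-1/2}$ is attained, and our $N_0$ is ineffective because Section IV uses a limiting argument. The method also requires a strictly less capable channel of the same capacity. The BSC has none, so a polynomial gap there calls for a further idea.

## Appendix A: Proof of Proposition III.1

Suppose two channels have equal capacity and $\mu_k(W)-\mu_k(W')$ changes sign once, from negative to positive. Then the tail sums in $\Lambda_W-\Lambda_{W'}$ are nonnegative, and the first is positive. Hence $W\succ W'$, provided $\Lambda_{W'}$ is bounded.

For a channel with a compactly supported density, $\mu_k$ decreases strictly and $\mu_k^{1/k}$ increases strictly. So it lies strictly between the BEC and the BSC of the same capacity. Truncated Gaussian channels are log-concave and have every capacity in $(0,1)$. This proves the claim for the BEC.

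The function $\Lambda_{\rm BEC}$ diverges at $t=1$, and every $\Lambda$ is increasing on $[0,1]$. A BSC of very small crossover probability, followed by erasures to match the capacity, approximates $\Lambda_{\rm BEC}$ locally uniformly on $[0,1)$. It therefore serves as the channel $V$ of Section V.

Now let $W$ be Gaussian. Take two channels $W_a\succ W_b$ with smooth compactly supported densities, choosing $W_b$ close to a BSC. For small $\varepsilon$, the law $W+\varepsilon(W_b-W_a)$ has a strongly log-concave $\varphi$. It has the capacity of $W$ and a strictly smaller $\Lambda$. Truncate $\varphi$ far out, and dilate it slightly to restore the capacity. Strictness is preserved, because $\Lambda(t)$ is the mean of a continuous function of $(Y,t)$ with at most linear growth in $Y$. ∎

## Appendix B: Proof of Lemma V.1

We first approximate $m$ by a map whose Jacobian has small operator norm. Under a uniform codeword, reveal the additional observations $sX+B_s$ for $0\le s\le\varepsilon=N^{-1/10}$, where $B$ is a Brownian motion. Let $\Sigma_s$ be the posterior covariance matrix, and put $M_s=\int_0^s\Sigma_{s'}\,ds'$.

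Comparison with a linear estimator, as in [22], gives $\mathbb E[\Sigma_{s'}\mid\mathcal F_s]\preceq\min(N,1/(s'-s))\,I$ for $s'>s$. Hence
$$A_s:=\mathbb E[M_\varepsilon-M_s\mid\mathcal F_s]\preceq(1+\ln N)I.$$
Differentiating $M_s^3$ and then $M_s^2$, and applying Cauchy-Schwarz, we obtain
$$\begin{aligned}\mathbb E\operatorname{tr}M_\varepsilon^3&=3\,\mathbb E\!\int_0^\varepsilon\!\operatorname{tr}(M_s^2\Sigma_s)\,ds=6\,\mathbb E\!\int_0^\varepsilon\!\operatorname{tr}(M_s\Sigma_sA_s)\,ds\\&\le K\ln N\,\big(N\varepsilon\,\mathbb E\operatorname{tr}M_\varepsilon^3\big)^{1/2}.\end{aligned}$$
So $\mathbb E\operatorname{tr}M_\varepsilon^3\le KN\varepsilon\ln^2N$. By invariance, the same bound holds under the all-ones word. Define
$$\tilde m(Y)=\frac1\varepsilon\int_0^\varepsilon\mathbb E_B\,m(Y+s\mathbf 1+B_s)\,ds.$$
Its Jacobian in $Y$ is $\mathbb E_BM_\varepsilon/\varepsilon$, so $\mathbb E\|\nabla\tilde m\|_{\rm op}^2\le N^{0.9}$.

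By the martingale property, $\|\tilde m_0-m_0\|^2$ is at most the increase of $\mathbb Em_0^2$ from $\sigma$ to $\sigma+\varepsilon$. Its integral over $\sigma$ is thus at most $\varepsilon$. Call $\sigma$ typical when it is at most $N^{-1/20}$.

Each of $g_j$, $\omega(t_j)$ and $t_j^2$ is a bounded function of $(m_j,\xi_j)$. After $\xi_j$ is clipped at $\pm2\sqrt{\ln N}$, these functions are $N^{o(1)}$-Lipschitz. Substitute $\tilde m$ for $m$. This changes each $f_j$ in (i) by at most $MN^{-1/40+o(1)}$ in $L^2$. It produces a bounded equivariant family $\tilde f$ with
$$\mathbb E\|\nabla\tilde f\|_{\rm op}^2\le M^2N^{0.9+o(1)}.$$

For (i), compute covariances under the kernel of $T_a$. The Poincaré inequality gives
$$\mathbb E\|\operatorname{Cov}(\tilde f,\tilde f')\|_{\rm HS}^2\le\mathbb E\big[\|\operatorname{Cov}\tilde f\|_{\rm op}\operatorname{tr}\operatorname{Cov}\tilde f'\big]\le M^2N^{1.9+o(1)}.$$
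All off-diagonal entries have the same law, by double transitivity. This proves (i).

For (ii), let $\tilde f_j\in[0,1]$ approximate $t_j^2$. By (G3), the matrix with entries $\langle\nabla T_a\tilde f_i,\nabla\tilde f_j\rangle$ has Hilbert-Schmidt norm at most $\sqrt{N/(e^{2a}-1)}\,\|\nabla\tilde f\|_{\rm op}$. So each off-diagonal entry has mean absolute value at most $N^{-1/20+o(1)}(e^{2a}-1)^{-1/2}$. By (G1) and the product rule, for $i\notin S$,
$$\Big|\operatorname{Cov}\Big(\tilde f_i,\prod_{j\in S}\tilde f_j\Big)\Big|\le|S|N^{-1/20+o(1)}.$$
Removing one factor at a time proves (ii). ∎
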